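\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\kk{\Bbbk}
\newcommand\M{\mathcal{M}}
\newcommand\N{\mathcal{N}}
\newcommand\dD{\dot{D}}
\newcommand\homred{\tilde H}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\lk}{lk}

\title{Cohomological dimensions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{cohomological dimension} $\cd_R G$ of a group $G$ over a ring $R$ is the largest degree in which $G$ has non-zero cohomology with coefficients in some $RG$-module. Bestvina and Mess found torsion-free hyperbolic groups with $\cd_\Q G=2$ and $\cd_\Z G=3$, and Davis asked whether the ratio $\cd_\Q G/\cd_\Z G$ of a torsion-free hyperbolic group can be less than $2/3$. We answer this question with a group satisfying $\cd_\Q G=3$ and $\cd_\Z G=5$. More generally, we show that the Leray numbers of any finite simplicial complex, over all fields at once, are the cohomological dimensions of a torsion-free hyperbolic group. We then construct a flag complex with Leray number $3$ over $\Q$ and $5$ over $\FF_2$. This complex also yields right-angled Coxeter groups with ratio $3/5$, and rationally $3k$-Leray complexes that are not $(5k-1)$-collapsible.
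\end{abstract}

\section{Introduction}

The \emph{cohomological dimension} of a group $G$ over a ring $R$, written $\cd_R G$, is the supremum of the integers $j$ such that $H^j(G,A)\neq0$ for some $RG$-module $A$. One always has $\cd_\Q G\le\cd_\Z G$, and both numbers are finite if $G$ is torsion-free and hyperbolic in the sense of Gromov. In 1991, Bestvina and Mess~\cite{bm} showed that the inequality can be strict for such a group: in their examples the two dimensions are $2$ and $3$. A problem of Davis, recorded in Kapovich's list~\cite{kapovich}, asks whether there is a torsion-free hyperbolic group $G$ with
\[ \frac{\cd_\Q G}{\cd_\Z G}<\frac23 .\]
In this paper, we construct such groups, using Leray numbers, which also arise in the study of Helly numbers.

\subsection{Our results}

Our answer to Davis's problem is the following theorem.

\begin{theorem}\label{thm:main}
There is a torsion-free hyperbolic group $G$ with $\cd_\Q G=3$ and $\cd_\Z G=5$. More generally, for all integers $a$ and $b$ with $1\le a\le b\le 5a/3$, there is a torsion-free hyperbolic group $G$ with $\cd_\Q G=a$ and $\cd_\Z G=b$.
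\end{theorem}

\noindent
We deduce it from a statement that turns questions of this kind into questions on finite simplicial complexes. It involves the following invariant.

\begin{definition}\label{def:leray}
The \emph{Leray number} $L_\kk(K)$ of a finite simplicial complex $K$ over a field $\kk$ is the smallest integer $\ell\ge0$ such that $\homred_j(\lk_K\sigma,\kk)=0$ for every $j\ge\ell$ and every simplex $\sigma$ of $K$, the empty one included.
\end{definition}

\begin{theorem}\label{thm:realization}
For every finite simplicial complex $K$ there is a torsion-free hyperbolic group $G$ such that $\cd_\kk G=L_\kk(K)$ for every field $\kk$, and $\cd_\Z G=\max_\kk L_\kk(K)$.
\end{theorem}

\noindent
Here $K$ is arbitrary: it need not be flag, and it may have induced cycles of length four. In particular, we are free to take joins. The second half of our argument is the construction of a suitable complex.

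\begin{theorem}\label{thm:complex}
There is a $4$-dimensional flag complex $K$ on $116$ vertices with $L_\Q(K)=3$ and $L_{\FF_2}(K)=5$.
\end{theorem}

This complex has non-zero homology over $\FF_2$ in its top dimension, and no complex with that property and with $L_\Q=3$ has larger dimension (Lemma~\ref{lem:half}). Besides Theorem~\ref{thm:main}, we obtain, for every $k\ge1$,
\begin{itemize}
\item[(i)] a hyperbolic group whose boundary has dimension $5k-1$ and rational cohomological dimension $3k-1$,
\item[(ii)] a right-angled Coxeter group with virtual cohomological dimension $3k$ over $\Q$ and $5k$ over $\Z$, and
\item[(iii)] a simplicial complex that is $3k$-Leray over $\Q$ but is not $(5k-1)$-collapsible.
\end{itemize}
We do not know whether $3/5$ is the smallest possible ratio; see Remark~\ref{rem:limit}.

\subsection{Relation to previous work}

\paragraph{Dimensions of groups.}
The examples of Bestvina and Mess~\cite{bm} are finite-index subgroups of Coxeter groups whose nerve triangulates the projective plane. Further Coxeter groups whose dimension depends on the coefficients were studied by Dranishnikov~\cite{dranishnikov} and by Dicks and Leary~\cite{dl}; see also the book of Davis~\cite{davis}. Direct powers of the Bestvina--Mess groups have dimensions $2k$ and $3k$, so they do not lower the ratio, and they are not hyperbolic for $k\ge2$. We are not aware of an earlier example with a ratio below $2/3$, either among torsion-free hyperbolic groups or among Coxeter groups.

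That the dimension of a Coxeter group is governed by the links in its nerve goes back to Bestvina~\cite{bestvina} and Dranishnikov~\cite{dranishnikov}. Petrosyan and Prytu\l a~\cite{pp} extended Bestvina's method to actions with a strict fundamental domain, and the upper bound in Theorem~\ref{thm:realization} is an instance of this principle. Constantinescu, Kahle and Varbaro~\cite{ckv} related the dimension of a right-angled Coxeter group to Castelnuovo--Mumford regularity, and hence to Leray numbers. These groups, however, require a flag nerve, and they are hyperbolic only if that nerve has no induced $4$-cycle.

\paragraph{Leray numbers and multinerves.}
Kalai and Meshulam~\cite{km-proj} bounded Helly numbers by studying how Leray numbers behave under projections. Colin de Verdi\`ere, Ginot and Goaoc~\cite{cgg} extended their method to acyclic families. They replace the nerve of a family by its \emph{multinerve}, a poset that has one element for each connected component of each intersection and that projects onto the nerve. They control the homology in this poset through the order complexes $\dD(\cdot)$ of its upper intervals, by means of an index that they call $J$ and that equals the Leray number in the case of a simplicial complex.

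We also work with upper intervals, in their notation, and our poset can be viewed as part of the multinerve of a family of subgraphs of a Cayley graph, where the components of the intersections are cosets. The nerve of these cosets has very large dimension, but the poset of components projects onto $K$ and has the same upper intervals as $K$.

\paragraph{Simplicial non-positive curvature.}
Januszkiewicz and \'Swi\k{a}tkowski~\cite{js} introduced the combinatorial curvature condition that we use. They also constructed hyperbolic groups of every dimension from simplices of large finite groups, and our groups follow the same pattern. The finite groups that we need are supplied by a theorem of Otto~\cite{otto}, proven for the purposes of finite model theory.

\subsection{Proof outline}

Given $K$, we choose a finite group $\Gamma$ with a subgroup $\Gamma_\sigma$ for every simplex $\sigma$ of $K$, in such a way that the cosets of these subgroups form no short cycles. The nerve of the cosets is then negatively curved in the simplicial sense, so it is a classifying space for a torsion-free hyperbolic group $G$. It has the homotopy type of the poset of cosets, whose upper intervals are subdivisions of the links of $K$. This bounds $\cd_\kk G$ from above by $L_\kk(K)$, and a count of linear equations produces a cycle that attains the bound.

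To prove Theorem~\ref{thm:complex}, we need a $4$-dimensional cycle modulo $2$ with no rational homology in dimensions $3$ and $4$, either globally or in the links of its vertices. We start from a $3$-dimensional pseudomanifold $P$ all of whose vertex links are non-orientable surfaces. The product of $P$ with a circle meets the local condition. It fails the global one, because every class in $H_2(P,\Q)$ sweeps out a $3$-dimensional class. We therefore twist the product by an automorphism of $P$ that fixes no non-zero class in $H_2(P,\Q)$. The clique complex of the Paley graph of order $29$ has all the required properties.

\paragraph{Organization.}
Section~\ref{sec:posets} sets up the notation and introduces the poset of cosets. We prove Theorem~\ref{thm:realization} in Section~\ref{sec:realization} and Theorem~\ref{thm:complex} in Section~\ref{sec:complex}; these two sections can be read independently. Section~\ref{sec:proof} combines them to prove Theorem~\ref{thm:main}, and Section~\ref{sec:applications} gives the consequences (i)--(iii). Standard facts on mapping tori are collected in Appendix~\ref{app:torus}.

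\section{Leray numbers and posets of cosets}
\label{sec:posets}

This section fixes our conventions, states the two external results on which Theorem~\ref{thm:realization} depends, and defines the poset used in its proof.

\subsection{Preliminaries on simplicial complexes}

\paragraph{Links and joins.}
Our simplicial complexes contain the empty simplex. The \emph{link} of a simplex $\sigma$ of $K$ is $\lk_K\sigma=\{\tau\in K\mid\tau\cap\sigma=\emptyset,\ \tau\cup\sigma\in K\}$. Thus $\lk_K\emptyset=K$, and the link of a maximal simplex is $\{\emptyset\}$, whose reduced homology is one copy of the coefficients in dimension $-1$. Definition~\ref{def:leray} agrees with the usual definition by induced sub-complexes~\cite[Proposition~3.1]{km-int}. Clearly $L_\kk(K)\le\dim K+1$. The links in a join $K*K'$ are the joins of a link in $K$ with a link in $K'$, so the K\"unneth formula gives
\begin{equation}\label{eq:join}
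L_\kk(K*K')=L_\kk(K)+L_\kk(K').
\end{equation}

\paragraph{Nerves and order complexes.}
The \emph{nerve} of a finite family $(C_i)_{i\in I}$ of non-empty sets, possibly with repetitions, is the complex on $I$ whose non-empty simplices index the sub-families with a common point. By the Nerve theorem~\cite[Theorem~10.6]{bjorner}, a finite complex has the homotopy type of the nerve of any cover by sub-complexes all of whose non-empty intersections are contractible.

The \emph{order complex} of a poset has the chains of the poset as its simplices. As in~\cite{cgg}, for an element $p$ we write $D(p)$ and $\dD(p)$ for the order complexes of $\{q\mid q\succeq p\}$ and $\{q\mid q\succ p\}$. The first is a cone over the second.

\paragraph{Large complexes.}
A complex is \emph{flag} if every set of pairwise adjacent vertices is a simplex. It is \emph{$7$-large} if it is flag and its graph has no induced cycle of length $4$, $5$ or $6$. It is \emph{locally $7$-large} if the link of every non-empty simplex is $7$-large.

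\begin{theorem}[Januszkiewicz--\'Swi\k{a}tkowski {\cite[Theorems~2.1 and~4.1]{js}}]\label{thm:js}
A finite-dimensional, connected, simply connected and locally $7$-large simplicial complex is contractible, and its graph is Gromov hyperbolic.
\end{theorem}

\subsection{Posets of cosets}\label{sec:cosets}

Let $\Gamma$ be a group generated by a family $(s_e)_{e\in E}$ of pairwise distinct elements of order two. For $\alpha\subseteq E$, let $\Gamma[\alpha]$ be the subgroup generated by $\{s_e\mid e\in\alpha\}$. A \emph{standard coset} is a left coset of one of these subgroups. A \emph{coset cycle} of length $n\ge3$ is a sequence $(g_i,\alpha_i)_{i\in\Z/n\Z}$, with $g_i\in\Gamma$ and $\alpha_i\subseteq E$, such that for every $i$
\[ g_{i+1}\in g_i\Gamma[\alpha_i]
\qquad\text{and}\qquad
g_i\Gamma[\alpha_{i-1}\cap\alpha_i]\;\cap\; g_{i+1}\Gamma[\alpha_i\cap\alpha_{i+1}]=\emptyset .\]

\begin{theorem}[Otto~\cite{otto}]\label{thm:otto}
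For every finite set $E$ and every integer $N$ there is a finite group $\Gamma$, generated by pairwise distinct elements $(s_e)_{e\in E}$ of order two, such that (a) $\Gamma[\alpha]\cap\Gamma[\beta]=\Gamma[\alpha\cap\beta]$ for all $\alpha,\beta\subseteq E$, and (b) $\Gamma$ has no coset cycle of length at most $N$.
\end{theorem}

Until the end of Section~\ref{sec:realization}, we fix a finite simplicial complex $K$ with vertex set $V\ne\emptyset$. We let $\Gamma$ be given by Theorem~\ref{thm:otto} for
\[ E=V\times\{0,1\}\qquad\text{and}\qquad N=\max(6,|V|).\]
For $\sigma\subseteq V$ we put $\Gamma_\sigma=\Gamma[\sigma\times\{0,1\}]$, so that $\Gamma_\sigma\cap\Gamma_\tau=\Gamma_{\sigma\cap\tau}$.

\begin{lemma}\label{lem:large}
(i) The nerve of any finite family of standard cosets is $7$-large.
(ii) For $\sigma\subseteq V$ and $v\in V\setminus\sigma$, the index of $\Gamma_\sigma$ in $\Gamma_{\sigma\cup\{v\}}$ is greater than $|V|$.
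\end{lemma}
\begin{proof}
By (a), a coset of $\Gamma[\alpha]$ and a coset of $\Gamma[\beta]$ are disjoint or intersect in a coset of $\Gamma[\alpha\cap\beta]$. Suppose that $(C_i)_{i\in\Z/n\Z}$, with $n\ge3$, are standard cosets such that
\begin{equation}\label{eq:cycle}
C_{i-1}\cap C_i\neq\emptyset\quad\text{and}\quad C_{i-1}\cap C_i\cap C_{i+1}=\emptyset\qquad\text{for every } i.
\end{equation}
Choose $g_i\in C_{i-1}\cap C_i$ and write $C_i=g_i\Gamma[\alpha_i]$. Then $C_{i-1}\cap C_i=g_i\Gamma[\alpha_{i-1}\cap\alpha_i]$, so $(g_i,\alpha_i)$ is a coset cycle. Hence \eqref{eq:cycle} forces $n>N$.

The case $n=3$ shows that three pairwise intersecting standard cosets have a common point. Consequently, in any pairwise intersecting family of standard cosets we may replace two members by their intersection and keep a pairwise intersecting family. By induction, the whole family has a common point, so the nerve in (i) is flag. An induced cycle of length $n\ge4$ in that nerve satisfies \eqref{eq:cycle}, so $n>6$. This proves (i).

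The group $\Gamma_{\{v\}}$ is generated by two distinct involutions, so it is dihedral of some order $n\ge4$. The cosets of the two generating subgroups of order two are the edges of an $n$-gon with vertex set $\Gamma_{\{v\}}$, and they satisfy \eqref{eq:cycle}. Hence $n>|V|$. As $\Gamma_{\{v\}}\cap\Gamma_\sigma$ is trivial, the elements of $\Gamma_{\{v\}}$ lie in distinct cosets of $\Gamma_\sigma$, which proves (ii).
\end{proof}

We define the \emph{poset of cosets} of $K$ as
\[ \M=\{(C,\sigma)\mid \sigma\in K\text{ and $C$ is a left coset of }\Gamma_\sigma\text{ in }\Gamma\},\]
where $(C,\sigma)\preceq(C',\sigma')$ if $C\subseteq C'$ and $\sigma\subseteq\sigma'$. We let $X$ be the order complex of $\M$, and $\N$ the nerve of the family $(C)_{(C,\sigma)\in\M}$ of subsets of $\Gamma$.

\begin{remark}
For $v\in V$, let $\Lambda_v$ be the Cayley graph of $\Gamma$ with the edges labelled $(v,0)$ or $(v,1)$ removed. The cosets of $\Gamma_\sigma$ are the vertex sets of the connected components of $\bigcap_{v\notin\sigma}\Lambda_v$. Up to reversing the order, $\M$ is thus the part of the multinerve~\cite{cgg} of $(\Lambda_v)_{v\in V}$ that lies over the complements of the simplices of $K$.
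\end{remark}

\begin{lemma}\label{lem:upper}
For every $p=(C,\sigma)\in\M$, the projection $(C',\tau)\mapsto\tau$ identifies $\dD(p)$ with the order complex of $\{\tau\in K\mid\tau\supsetneq\sigma\}$, that is, with the barycentric subdivision of $\lk_K\sigma$.
\end{lemma}
\begin{proof}
For $\tau\supseteq\sigma$, exactly one coset of $\Gamma_\tau$ contains $C$, and this coset grows with $\tau$.
\end{proof}

\section{Realization theorem}
\label{sec:realization}

We now prove Theorem~\ref{thm:realization} for the group $G=\pi_1(\N)$. The geometry of $G$ is read on the nerve $\N$, and its cohomology on the poset $\M$.

\subsection{The classifying space}

\begin{lemma}\label{lem:aspherical}
The complexes $\N$ and $X$ are connected, aspherical and homotopy equivalent. Their fundamental group $G$ is torsion-free and hyperbolic.
\end{lemma}
\begin{proof}
Every vertex of $\N$ is equal or adjacent to a vertex $(\{g\},\emptyset)$. For $e=(v,i)\in E$, the vertices $(\{g\},\emptyset)$ and $(\{gs_e\},\emptyset)$ have the common neighbor $(g\Gamma_{\{v\}},\{v\})$. Since the $s_e$ generate $\Gamma$, the complex $\N$ is connected.

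Let $S$ be a non-empty simplex of $\N$, and let $C_S$ be the intersection of its cosets. The link of $S$ is the nerve of the non-empty sets $C\cap C_S$, where $(C,\sigma)$ ranges over $\M\setminus S$. These sets are standard cosets, so $\N$ is locally $7$-large by Lemma~\ref{lem:large}(i). Theorem~\ref{thm:js} therefore applies to the universal cover of $\N$. Thus $\N$ is aspherical, and $G$ acts properly and cocompactly on a locally finite hyperbolic graph. It follows that $G$ is hyperbolic. It is torsion-free because it has a finite-dimensional classifying space.

For a non-empty $U\subseteq\Gamma$, let $\M_U=\{(C,\sigma)\in\M\mid U\subseteq C\}$. If $\M_U$ is not empty then it has a least element, obtained by intersecting all its cosets and all its simplices. The order complexes of the posets $\M_{\{g\}}$, $g\in\Gamma$, cover $X$, and their intersections are the order complexes of the posets $\M_U$, which are empty or cones. The full simplices on the sets $\M_{\{g\}}$ cover $\N$, and their intersections are the full simplices on the sets $\M_U$. These two covers have the same nerve, so $X$ and $\N$ are homotopy equivalent by the Nerve theorem.
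\end{proof}

\subsection{Proof of the realization theorem}

For $i\ge0$, let $X_i$ be the order complex of $\{(C,\sigma)\in\M\mid|\sigma|\ge i\}$. Then $X=X_0\supseteq X_1\supseteq\cdots$, and $X_i$ has no vertex when $i$ is large.

\begin{lemma}\label{lem:filtration}
For every $\Z G$-module $A$, viewed as a local system on $X$, and all $i,j\ge0$,
\[ H^j(X_i,X_{i+1};A)\;\cong\bigoplus_{(C,\sigma)\in\M,\ |\sigma|=i}\homred^{j-1}(\lk_K\sigma,A),\]
where the coefficients on the right are constant. The same holds for homology.
\end{lemma}
\begin{proof}
The elements $p=(C,\sigma)$ with $|\sigma|=i$ are minimal among the vertices of $X_i$ and pairwise incomparable. Every simplex of $X_i$ outside $X_{i+1}$ thus contains exactly one of them. Hence the relative cochain complex of $(X_i,X_{i+1})$ is the direct sum of those of the pairs $(D(p),\dD(p))$. Since $D(p)$ is a cone, the local system is constant on it, and $H^j(D(p),\dD(p);A)\cong\homred^{j-1}(\dD(p),A)$. We conclude with Lemma~\ref{lem:upper}. The proof for homology is identical.
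\end{proof}

\begin{lemma}\label{lem:top}
If $\kk$ is a field and $\ell=L_\kk(K)$, then $H_\ell(X,\kk)\neq0$.
\end{lemma}
\begin{proof}
This is clear if $\ell=0$, so assume $\ell\ge1$. Choose $\sigma\in K$ with $\homred_{\ell-1}(\lk_K\sigma,\kk)\ne0$, and let $i=|\sigma|$. By Lemma~\ref{lem:filtration}, $H_{\ell+1}(X_m,X_{m+1};\kk)=0$ for every $m$. Hence $H_{\ell+1}(X,X_i;\kk)=0$, and $H_\ell(X_i,\kk)$ injects into $H_\ell(X,\kk)$. It suffices to find a non-zero class in $H_\ell(X_i,\kk)$.

Consider the functions $f\colon\Gamma/\Gamma_\sigma\to\kk$ such that
\begin{equation}\label{eq:sum}
\sum_{C\subseteq C'}f(C)=0
\end{equation}
for every $v\in V\setminus\sigma$ and every coset $C'$ of $\Gamma_{\sigma\cup\{v\}}$. By Lemma~\ref{lem:large}(ii), this linear system has fewer equations than unknowns. Fix a non-zero solution $f$. For $\tau\supsetneq\sigma$ and $v\in\tau\setminus\sigma$, a coset of $\Gamma_\tau$ is a disjoint union of cosets of $\Gamma_{\sigma\cup\{v\}}$. So \eqref{eq:sum} holds for every coset $C'$ of every $\Gamma_\tau$ with $\tau\supsetneq\sigma$.

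Let $z$ be a reduced $(\ell-1)$-cycle that is not a boundary in the order complex of $\{\tau\in K\mid\tau\supsetneq\sigma\}$. For $C\in\Gamma/\Gamma_\sigma$, let $z_C$ be its copy in $\dD(C,\sigma)$ given by Lemma~\ref{lem:upper}. Let $c_C$ be the cone over $z_C$ with apex $(C,\sigma)$, so that $\partial c_C=z_C$, and put $c=\sum_Cf(C)\,c_C$. The boundary $\partial c$ is supported on simplices $(C_1,\tau_1)\prec\dots\prec(C_\ell,\tau_\ell)$ with $\tau_1\supsetneq\sigma$, and its coefficient on such a simplex is
\[ z(\tau_1,\dots,\tau_\ell)\sum_{C\subseteq C_1}f(C)=0 .\]
Thus $c$ is a cycle of $X_i$. Under the isomorphism of Lemma~\ref{lem:filtration}, its image in $H_\ell(X_i,X_{i+1};\kk)$ has the component $f(C)[z]$ at $(C,\sigma)$. As $f\ne0$, the class of $c$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
If $K$ has no vertex, we take the trivial group. Otherwise, let $G$ be as in Lemma~\ref{lem:aspherical}, so that $H^j(G,A)=H^j(X,A)$ for every $\Z G$-module $A$.

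Let $A$ be a $\kk G$-module and $j>L_\kk(K)$. All the groups $H^j(X_i,X_{i+1};A)$ vanish by Lemma~\ref{lem:filtration}, so $H^j(X,A)=0$. Hence $\cd_\kk G\le L_\kk(K)$. Lemma~\ref{lem:top} gives the reverse inequality, since $H^\ell(X,\kk)$ is dual to $H_\ell(X,\kk)$.

Now let $\ell=\max_\kk L_\kk(K)$. Every $\kk G$-module is a $\Z G$-module, so $\cd_\Z G\ge\ell$. By the universal coefficient theorem, the reduced integral homology of every link of $K$ vanishes in dimensions $\ell$ and higher and is free in dimension $\ell-1$. Its reduced cohomology with coefficients in any abelian group therefore vanishes in dimensions $\ell$ and higher. Lemma~\ref{lem:filtration} now gives $\cd_\Z G\le\ell$.
\end{proof}

\section{Mapping torus of a Paley complex}
\label{sec:complex}

This section proves Theorem~\ref{thm:complex}. We describe the $3$-dimensional complex $P$, prove a general lower bound on $L_\Q$, and then pass to the mapping torus.

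\subsection{The Paley complex}

Let $x_i=24^i\in\FF_{29}$. Since $24^2=24+1$ and $24^7=1$ in $\FF_{29}$, we can take $i\in\Z/7\Z$, and
\[ (x_0,\dots,x_6)=(1,24,25,20,16,7,23),\qquad x_{i+2}=x_i+x_{i+1}.\]
The fourteen elements $\pm x_i$ are distinct. They are the non-zero squares of $\FF_{29}$:
\begin{equation}\label{eq:squares}
1,\ 4,\ 5,\ 6,\ 7,\ 9,\ 13,\ 16,\ 20,\ 22,\ 23,\ 24,\ 25,\ 28 .
\end{equation}
The \emph{Paley graph} joins two elements of $\FF_{29}$ when their difference is a non-zero square. Let $P$ be the flag complex with this graph. The maps $t\mapsto qt+c$, where $q$ is a non-zero square, are automorphisms of $P$, and they act transitively on its vertices and on its edges. We let $\varphi$ be the automorphism $t\mapsto t+1$.

\begin{lemma}\label{lem:paley}
The complex $P$ is $3$-dimensional, with $7\cdot29$ edges, $14\cdot29$ triangles and $7\cdot29$ tetrahedra. Every triangle lies in exactly two tetrahedra. Moreover, $H_2(\lk_Pv,\Q)=0$ for every vertex $v$.
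\end{lemma}
\begin{proof}
By \eqref{eq:squares}, the common neighbors of $0$ and $1$ are $5,6,7,23,24,25$. Cyclically consecutive terms of this list differ by $1$, $16$ or $20$, which are squares. The other pairs differ by $2$, $17$, $18$ or $19$, which are not. So the link of $\{0,1\}$, and hence that of every edge, is a hexagon. Since the graph is $14$-regular, the first two assertions follow.

It also follows that $\lk_P0$ is a closed surface with vertices $\pm x_i$. It is connected, because $x_i$ is adjacent to $x_{i+1}$, $-x_i$ to $-x_{i+1}$, and $x_0=1$ to $-x_1=5$. Multiplying the tetrahedron $\{0,1,24,25\}$ by $x_i$, we see that this surface contains the seven oriented triangles $T_i=[x_i,x_{i+1},x_{i+2}]$. Let $a_i$ be the coefficient of $T_i$ in a rational $2$-cycle of the surface. The edge $[x_i,x_{i+1}]$ lies only in $T_{i-1}$ and $T_i$, and it has coefficient $+1$ in the boundary of both. Hence $a_{i-1}+a_i=0$ for all $i$ and, $7$ being odd, every $a_i$ is zero. A $2$-cycle of a connected closed surface that vanishes on one triangle vanishes everywhere. So $H_2(\lk_P0,\Q)=0$, and the other vertices follow by symmetry.
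\end{proof}

\begin{lemma}\label{lem:invariants}
(i) $H_3(P,\FF_2)$ contains a non-zero class fixed by $\varphi$.
(ii) $H_3(P,\Q)=0$.
(iii) No non-zero class of $H_2(P,\Q)$ is fixed by $\varphi$.
\end{lemma}
\begin{proof}
For (i), take the sum of all tetrahedra. For (ii), the tetrahedra of a rational $3$-cycle that contain a vertex $v$ define a $2$-cycle of $\lk_Pv$, which is zero by Lemma~\ref{lem:paley}.

For (iii), let $I_j$ be the space of rational $j$-chains fixed by $\varphi$. The group generated by $\varphi$ has order $29$ and acts freely on the non-empty simplices of $P$, so
\[ \dim I_1=7,\qquad\dim I_2=14,\qquad\dim I_3=7 .\]
The chains $e_i=\sum_{t\in\FF_{29}}[t,t+x_i]$ form a basis of $I_1$, and
\[ \partial\sum_{t\in\FF_{29}}[t,\,t+x_i,\,t+x_{i+2}]=e_i+e_{i+1}-e_{i+2}.\]
These seven vectors are the rows of a circulant matrix whose eigenvalues are $1+\zeta-\zeta^2$ for $\zeta^7=1$. No eigenvalue vanishes, since the roots of $1+\zeta-\zeta^2$ are $(1\pm\sqrt5)/2$. Thus $\partial\colon I_2\to I_1$ is onto, and its kernel has dimension $7$. By (ii), $\partial\colon I_3\to I_2$ is injective, so its image is all of this kernel. In other words, every $2$-cycle fixed by $\varphi$ is a boundary. By averaging over the powers of $\varphi$, every fixed class is represented by such a cycle.
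\end{proof}

\begin{remark}
The tetrahedra of $P$ are the parallelograms $t+\{0,x_i,x_{i+1},x_i+x_{i+1}\}$. The model for $P$ is the layered triangulation of a punctured-torus bundle, as described by Floyd and Hatcher~\cite{fh}, with monodromy the seventh power of the Fibonacci matrix. The links are non-orientable because this matrix has determinant $-1$. We do not use this description.
\end{remark}

\subsection{A lower bound on the rational Leray number}

The next lemma determines the exact value of $L_\Q$ for our example, and shows that the example is extremal. It is not needed for the inequality $\cd_\Q G/\cd_\Z G\le3/5$.

\begin{lemma}\label{lem:half}
Let $K$ be a finite complex of dimension $n-1\ge0$ such that $\homred_{n-1}(K,\kk)\ne0$ for some field $\kk$. Then $n\le2L_\Q(K)-1$.
\end{lemma}
\begin{proof}
Let $d=L_\Q(K)$, and let $\Sigma$ be the sub-complex generated by the support of a non-zero reduced $(n-1)$-cycle over $\kk$. Let $f$ and $r$ be the numbers of simplices of $\Sigma$ with $n$ and $n-1$ vertices, respectively. Each of the latter lies in at least two of the former, so $2r\le nf$.

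By Hochster's formula, the Stanley--Reisner ring $\Q[K]$ has Castelnuovo--Mumford regularity $d$ (see~\cite{km-int}). It is a finite module over the polynomial ring $R=\Q[\theta_1,\dots,\theta_n]$ on a linear system of parameters. Regularity is determined by local cohomology, so it is the same over $R$, and it bounds the degrees of minimal generators~\cite[Chapter~4]{eisenbud}. Hence $\Q[K]$, and with it its quotient $\Q[\Sigma]$, is generated over $R$ in degrees at most $d$.

The rank of $\Q[\Sigma]$ over $R$ is its multiplicity $f$. We can thus select $f$ homogeneous generators that are independent over $R$, one of which is $1$. Their degrees satisfy $d_1+\dots+d_f\le d(f-1)$. Comparing the Hilbert series of $\Q[\Sigma]$ with that of the free module they span, and multiplying by $(1-t)^n$, we get
\[ \sum_{\sigma\in\Sigma}t^{|\sigma|}(1-t)^{n-|\sigma|}\;\ge\;\sum_{j=1}^ft^{d_j}\qquad\text{for }0<t<1.\]
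Both sides equal $f$ at $t=1$, so their derivatives at that point satisfy $nf-r\le\sum_jd_j\le d(f-1)$. With $2r\le nf$, this gives $nf\le2d(f-1)$, and so $n<2d$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:complex}}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Let $K$ be the triangulation of the mapping torus of $\varphi\colon P\to P$ given by Lemma~\ref{lem:torus} (in Appendix~\ref{app:torus}). It is a $4$-dimensional flag complex with $4\cdot29=116$ vertices, and over any field there is an exact sequence
\[ H_j(P)\longrightarrow H_j(K)\longrightarrow H_{j-1}(P)\xrightarrow{\ \varphi_*-1\ }H_{j-1}(P).\]
By Lemma~\ref{lem:invariants}(i), $H_4(K,\FF_2)\neq0$. Hence $L_{\FF_2}(K)=5$, and $L_\Q(K)\ge3$ by Lemma~\ref{lem:half}.

It remains to check that $\homred_j(\lk_K\sigma,\Q)=0$ for all $j\ge3$ and $\sigma\in K$. For $\sigma=\emptyset$, this follows from the exact sequence and Lemma~\ref{lem:invariants}(ii)--(iii). If $\sigma$ is a vertex, then by Lemma~\ref{lem:torus} the group in question is $\homred_{j-1}(\lk_Pv,\Q)$ for a vertex $v$ of $P$, and it vanishes by Lemma~\ref{lem:paley}. All other links have dimension at most $2$.
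\end{proof}

\section{Hyperbolic groups with small rational dimension}
\label{sec:proof}

Theorem~\ref{thm:main} now follows by applying the realization theorem to joins.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $b-a=2i+j$ with $i\ge0$ and $j\in\{0,1\}$. The assumption $b\le5a/3$ reads $6i+3j\le2a$. As $2a-6i$ is even, this implies $6i+4j\le2a$, so that $m=a-3i-2j$ is non-negative.

Let $K_{a,b}$ be the join of $i$ copies of the complex of Theorem~\ref{thm:complex}, $j$ copies of a flag triangulation of the projective plane, and $m$ copies of the complex with two isolated vertices. The Leray numbers of these factors are listed in Table~\ref{tab:factors}. (The projective plane is rationally acyclic, and its vertex links are circles.) By \eqref{eq:join},
\[ L_\Q(K_{a,b})=3i+2j+m=a\qquad\text{and}\qquad L_{\FF_2}(K_{a,b})=5i+3j+m=b.\]
Since $K_{a,b}$ has dimension $b-1$, its Leray number is at most $b$ over every field. Theorem~\ref{thm:realization} provides the required group.
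\end{proof}

\begin{table}[ht]
\begin{center}
\begin{tabular}{|l||c|c|c|}
\hline
Complex & Dimension & $L_\Q$ & $L_{\FF_2}$\\
\hline\hline
Two isolated vertices & $0$ & $1$ & $1$\\
\hline
Triangulated projective plane & $2$ & $2$ & $3$\\
\hline
Mapping torus of the Paley complex & $4$ & $3$ & $5$\\
\hline
\end{tabular}
\caption{The factors of the complexes $K_{a,b}$.}\label{tab:factors}
\end{center}
\end{table}

\begin{remark}\label{rem:limit}
All three complexes of Table~\ref{tab:factors} attain the bound of Lemma~\ref{lem:half}. By that lemma, Theorem~\ref{thm:realization} gives a ratio greater than $1/2$ whenever $K$ has non-zero reduced homology in its top dimension over some field. We do not know whether the bound is attained for $L_\Q\ge4$, or whether other complexes lead to smaller ratios.
\end{remark}

\section{Three further gaps}
\label{sec:applications}

We end with the consequences announced in the introduction. Throughout, $k\ge1$, and $K_{3k,5k}$ is the join of $k$ copies of the complex of Theorem~\ref{thm:complex}. It is a flag complex.

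\paragraph{Boundaries of hyperbolic groups.}
For an infinite torsion-free hyperbolic group $G$ and $R\in\{\Z,\Q\}$, the cohomological dimension over $R$ of the boundary $\partial G$ is $\cd_RG-1$, and for $R=\Z$ it equals the covering dimension~\cite{bm}. Theorem~\ref{thm:main} thus gives boundaries of dimension $5k-1$ and rational dimension $3k-1$. In particular, there is a hyperbolic group whose boundary has dimension $4$ and rational dimension $2$.

\paragraph{Right-angled Coxeter groups.}
Let $W$ be the right-angled Coxeter group whose nerve is a flag complex $K$. Its virtual cohomological dimension over $R\in\{\Z,\Q\}$ is the largest $j$ such that $\homred^{j-1}(\lk_K\sigma,R)\ne0$ for some $\sigma\in K$, possibly empty (\cite{dranishnikov}; see also~\cite{bestvina,ckv}). For $K=K_{3k,5k}$ we obtain $\vcd_\Q W=3k$ and $\vcd_\Z W=5k$. So the ratio $3/5$ is also attained by a right-angled Coxeter group on $116$ generators.

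\paragraph{Collapsibility.}
An \emph{elementary $d$-collapse} removes a simplex that has at most $d$ vertices and lies in a unique maximal simplex, together with all the simplices containing it. A complex is \emph{$d$-collapsible} if a sequence of such steps removes all its vertices. Wegner~\cite{wegner} proved that nerves of convex sets in $\R^d$ are $d$-collapsible, and that a $d$-collapsible complex has Leray number at most $d$; the latter holds over every field. Matou\v{s}ek and Tancer~\cite{mt} constructed $2k$-Leray complexes that are not $(3k-1)$-collapsible. The complex $K_{3k,5k}$ is $3k$-Leray over $\Q$, and it is not $(5k-1)$-collapsible because its Leray number over $\FF_2$ is $5k$. For rational Leray numbers, this widens their gap from a factor $3/2$ to a factor $5/3$.

\appendix

\section{Elementary properties of mapping tori}
\label{app:torus}

The \emph{mapping torus} of a homeomorphism $\varphi$ of a space $Y$ is the quotient of $Y\times[0,4]$ that identifies $(y,4)$ with $(\varphi(y),0)$. (The length of the interval is chosen for convenience.) We record here the standard facts used in Section~\ref{sec:complex}.

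\begin{lemma}\label{lem:torus}
Let $\varphi$ be an automorphism of a flag complex $P$ with $n\ge1$ vertices. The mapping torus of $\varphi$ has a flag triangulation $K$ with $4n$ vertices and of dimension $\dim P+1$. Over any field, the following hold.
\begin{enumerate}
\item For every $j$ there is an exact sequence $H_j(P)\to H_j(K)\to H_{j-1}(P)\xrightarrow{\varphi_*-1}H_{j-1}(P)$.
\item For every vertex $w$ of $K$ there is a vertex $v$ of $P$ with $\homred_j(\lk_Kw)\cong\homred_{j-1}(\lk_Pv)$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the vertices of $P$. For $0\le i\le3$, give $|P|\times[i,i+1]$ its usual staircase triangulation. Its simplices are the sets $(\sigma\times\{i\})\cup(\tau\times\{i+1\})$ such that $\sigma\cup\tau\in P$ and $u\le v$ for all $u\in\sigma$ and $v\in\tau$. Since $P$ is flag, these conditions can be checked on pairs of vertices, so each of the four layers is flag. Each layer restricts to $P$ at both ends, so the layers can be glued cyclically, the last one to the first by $\varphi$. Two layers share at most one level, so the result $K$ is a simplicial complex. The four levels form a $4$-cycle, so pairwise adjacent vertices of $K$ lie in a single layer, and $K$ is flag.

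The first statement is the exact sequence of a mapping torus~\cite[Example~2.48]{hatcher}. For the second, a vertex $w=(v,i)$ has a neighborhood in $|K|$ homeomorphic to $|P|\times\R$, with $w$ corresponding to $(v,0)$. Excision and the K\"unneth formula give
\[ \homred_j(\lk_Kw)\cong H_{j+1}(|K|,|K|\setminus\{w\})\cong H_j(|P|,|P|\setminus\{v\})\cong\homred_{j-1}(\lk_Pv).\qedhere\]
\end{proof}

\end{document}
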